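# Viscosity-independent dissipation by internal wave attractors in smooth and polygonal domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ogilvie and Lin conjectured that when a periodically forced fluid has a wave attractor, its dissipation rate tends to a nonzero limit that depends neither on the size nor on the form of the damping. We prove this for the two-dimensional linearized Boussinesq equations with no-slip walls and hyperbolic attractors. The container may be smooth or polygonal. The damping may be viscosity, with any Prandtl number bounded below, or friction, or any mixture of these. We prove a uniform $L^2$ resolvent bound, strong convergence of the stream function, a formula for the limiting dissipation, and the validity of the predicted shear-layer profile.

## 1. Introduction

### 1.1. The problem

Let $\Omega\subset\mathbb R^2_{X,Z}$ be bounded and simply connected, and let $0<\lambda<1$. The time-periodic response of a uniformly stratified fluid to a force $\operatorname{Re}(e^{-i\lambda t}\mathbf f)$ satisfies
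$$
\begin{aligned}
(\mu-i\lambda)u-\nu\Delta u+\nabla P-b\,e_Z&=\mathbf f,\qquad \operatorname{div}u=0,\\
(\mu'-i\lambda)b-\kappa\Delta b+u_Z&=0 .
\end{aligned}\tag{1.1}
$$
Here $\nu$ is the viscosity, $\kappa$ the diffusivity, and $\mu,\mu'$ are friction coefficients. On $\partial\Omega$ we impose $u=0$ if $\nu>0$, and impermeability if $\nu=0$. If $\kappa>0$, then $b$ satisfies Dirichlet or Neumann conditions.

Fix $M\ge1$. We consider all nonnegative $\varepsilon=(\nu,\kappa,\mu,\mu')$ with
$$
\kappa\le M\nu,\qquad \mu'\le M\mu,\qquad h:=\nu^{1/3}+\mu>0\ \text{ small}.
$$
Constants never depend on $\varepsilon$, and all limits are taken as $h\to0$. With $\|\cdot\|$ the $L^2$ norm, the time-averaged dissipation rate is
$$
D_\varepsilon=\tfrac12\left(\nu\|\nabla u\|^2+\kappa\|\nabla b\|^2+\mu\|u\|^2+\mu'\|b\|^2\right).
$$

Write $u=(-\partial_Z\psi,\partial_X\psi)$ and $f=\partial_Z\mathbf f_X-\partial_X\mathbf f_Z$. Let $T=\mu'-\kappa\Delta\ge0$, with the boundary condition of $b$. Eliminating $b$ and $P$ gives
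$$
L_\varepsilon\psi:=-(\mu-i\lambda)\Delta\psi+\nu\Delta^2\psi-\partial_X(T-i\lambda)^{-1}\partial_X\psi=f,\qquad\psi\in\mathcal V,\tag{1.2}
$$
where $\mathcal V=H^2_0(\Omega)$ if $\nu>0$ and $\mathcal V=H^1_0(\Omega)$ if $\nu=0$. This equation has a unique solution $\psi_\varepsilon$ (see §2). The dissipation norm and its dual are
$$
|\phi|_\varepsilon^2=\mu\|\nabla\phi\|^2+\nu\|\nabla^2\phi\|^2,\qquad
|r|_*=\sup\{|\langle r,\phi\rangle|:\phi\in C_c^\infty(\Omega),\ |\phi|_\varepsilon\le1\}.
$$

We use the characteristic coordinates
$$
x=\lambda X+\sqrt{1-\lambda^2}\,Z,\qquad y=-\lambda X+\sqrt{1-\lambda^2}\,Z .
$$
They satisfy $|\nabla x|=|\nabla y|=1$ and $dx\wedge dy=J\,dX\wedge dZ$, where $J=2\lambda\sqrt{1-\lambda^2}$. The undamped operator is
$$
L_0=i\lambda\Delta-i\lambda^{-1}\partial_X^2=ic\,\partial_x\partial_y,\qquad c=4\lambda(1-\lambda^2).
$$

### 1.2. Assumptions

**(H1)** $\Omega$ is a Lipschitz domain bounded by finitely many regular $C^\infty$ closed arcs, which meet at *corners*. Each of $x|_{\partial\Omega}$ and $y|_{\partial\Omega}$ has exactly one local maximum and one local minimum. Their one-sided derivatives at corners are nonzero. Away from corners their only critical points are these extrema, which are then nondegenerate and are called *tangency points*.

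Let $\gamma_1$ exchange the two boundary points with the same $x$, and let $\gamma_2$ exchange those with the same $y$. These are orientation-reversing bi-Lipschitz involutions, and $\gamma_i$ is smooth near $q$ unless $q$ or $\gamma_iq$ is a corner. The *chess billiard map* is $\beta=\gamma_1\circ\gamma_2$. Let $\Sigma$ be its set of periodic points. Since $\gamma_i\beta\gamma_i=\beta^{-1}$, the set $\Sigma$ is invariant under both involutions. All its points have the same minimal period $n$.

**(H2)** $\Sigma$ is nonempty, contains no corner, and $(\beta^n)'\neq1$ on $\Sigma$.

**(H3)** No orbit of the group $\langle\gamma_1,\gamma_2\rangle$ contains both a corner and a tangency point.

For smooth domains (H3) is vacuous, and (H1)–(H2) are the Morse–Smale conditions of [DWZ]. For convex polygons with no characteristic side, (H1) and (H3) are automatic. For the trapezoids used in experiments, (H2) holds at almost every frequency in the range where $\beta$ fixes no corner ([LBC]; see [Li, §2.2]).

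Under (H1)–(H2), $\Sigma$ is finite and splits into attracting points $\Sigma^+$ and repelling points $\Sigma^-$, which alternate along $\partial\Omega$. On $\partial\Omega\setminus\Sigma$, the iterates $\beta^{\pm k}$ tend to $\Sigma^\pm$ locally uniformly. Each $\gamma_i$ exchanges $\Sigma^+$ and $\Sigma^-$, so $\Sigma$ contains no extremum of $x$ or $y$. No point is extremal for both $x$ and $y$, because it would be fixed by $\beta$.

An *attractor* $\Lambda$ is a closed polygonal path with vertices
$$
p_0\in\Sigma^+,\quad p_1=\gamma_2p_0,\quad p_2=\gamma_1p_1,\quad\dots,\quad p_{2n}=p_0 .
$$
We fix a base vertex $p_0$ on each attractor. The multiplier of $\Lambda$ is $m=m_\Lambda=(\beta^n)'(p_0)\in(0,1)$. By Sternberg's linearization theorem [St], there is a smooth, positively oriented boundary coordinate $z$ centred at $p_0$ in which $\beta^n$ is $z\mapsto mz$.

Let $\mathcal W_\Lambda$ be the space of holomorphic functions $W$ on the upper half-plane $\mathbb H$, modulo constants, such that $zW'(z)$ is invariant under $z\mapsto mz$ and
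$$
\|W\|_\Lambda^2:=\int_{\mathbb H\cap\{m<|z|<1\}}|W'|^2\,d\mathrm{Area}<\infty .
$$

### 1.3. Previous results

The conjecture is due to Ogilvie and Lin [OL]. Ogilvie [O] formulated it for two-dimensional containers with no-slip walls. He supported it by formal matched asymptotics and by computations in a quadrilateral, for both viscosity and friction. The rigorous results are as follows.

* **Without viscosity.** Dyatlov, Wang and Zworski [DWZ] proved a limiting absorption principle in smooth domains. Li [Li] extended it to domains with straight corners located at extrema of $x$ or $y$.
* **Without boundary.** For the pseudodifferential model of Colin de Verdière and Saint-Raymond [CS], Galkowski and Zworski [GZ] studied limits of viscous eigenvalues. Frantz and Wrochna [FW] proved convergence of the viscous stationary solution in that model.
* **With viscosity and boundary.** Jézéquel and Wang [JW] treat real-analytic boundaries. They prove invertibility in a fixed complex neighbourhood of $\lambda$, with uniform estimates on a complex deformation of $\Omega$. They expect the boundary layers at tangency points to cause major difficulties for a viscosity limit on $\Omega$ itself, and hence in the $C^\infty$ category.

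### 1.4. New results

**Theorem 1 (control estimate and uniform resolvent bound).** *Assume (H1)–(H2). Let $\psi\in\mathcal V$, $f\in L^2(\Omega)$ and $r\in\mathcal V^*$. Then*
$$
L_0\psi=f+r\quad\Longrightarrow\quad\|\psi\|\le C\left(|\psi|_\varepsilon+\|f\|+|r|_*\right),\tag{1.3}
$$
$$
L_\varepsilon\psi=f+r\quad\Longrightarrow\quad\|\psi\|+|\psi|_\varepsilon\le C\left(\|f\|+|r|_*\right).\tag{1.4}
$$

**Theorem 2 (the limiting dissipation).** *Assume (H1)–(H3), and let $\mathbf f\in H^1(\Omega;\mathbb C^2)$. There are $\psi_0$ and $D_0$, depending only on $\Omega,\lambda,\mathbf f$, such that*
$$
\psi_\varepsilon\to\psi_0\ \text{ in }L^2(\Omega),\qquad D_\varepsilon\to D_0 .
$$
*Moreover,*
$$
D_0\ \ge\ \frac{\pi}{4\sqrt{1-\lambda^2}}\sum_\Lambda\frac1{\log(1/m_\Lambda)}\left|\oint_\Lambda\mathbf f\cdot d\mathbf r\right|^2 .\tag{1.5}
$$
*In particular, $D_0>0$ for all $\mathbf f$ outside a proper closed subspace.*

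**Theorem 3 (formula, profile and rate).** *Assume in addition that $\mathbf f\in C^\infty(\overline\Omega)$. Then $\psi_0$ is the inviscid solution constructed in Proposition 8. With the functions $W_\Lambda\in\mathcal W_\Lambda$ given there,*
$$
D_0=\sqrt{1-\lambda^2}\,\sum_\Lambda\|W_\Lambda\|_\Lambda^2 .\tag{1.6}
$$
*The explicit shear layer $B_\varepsilon[W]$ of width $h$, defined in (5.4), satisfies*
$$
|\psi_\varepsilon-B_\varepsilon[W]|_\varepsilon\to0 .
$$
*If $\partial\Omega$ is smooth, then*
$$
\|\psi_\varepsilon-\psi_0\|+|\psi_\varepsilon-B_\varepsilon[W]|_\varepsilon+|D_\varepsilon-D_0|\le C_{\mathbf f}\,h^{1/4}.\tag{1.7}
$$
*Without friction this rate is $\nu^{1/12}$.*

To my knowledge, for $\nu>0$ these statements are new even for analytic boundaries.

The choice $\nu=0$, $\mu'=\mu$ is the inviscid problem at frequency $\lambda+i\mu$. Hence, up to conventions, $\psi_0$ is the limiting absorption solution of [DWZ, Li]. The choice $\kappa=\nu$ with Dirichlet conditions describes two-dimensional inertial waves in a rotating fluid, with $b$ the third velocity component.

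We do not treat spherical shells or the regime $\kappa/\nu\to\infty$. We also do not claim the complex eigenvalue-free region of [JW].

### 1.5. Method

We start from the idea of Christianson, Wang and Wang [CWW]. Under Morse–Smale dynamics, damping needs to act only at the attractor. The solution is regular at the repelling end of the dynamics, and propagation controls it everywhere else. They use this to prove a control estimate and a limiting absorption principle for a fixed damping function on a closed surface.

Vanishing viscosity is a damping of this kind. It acts at wavenumbers of order $\nu^{-1/3}$ and above, which rays reach by converging to an attractor. Estimate (1.3) is the corresponding control estimate, with the dissipation norm as the observed quantity. We prove it by duality, propagating along the chess billiard. At tangency points this argument needs only $H^1$ regularity of an inviscid solution, so the degenerate boundary layers never have to be resolved.

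We then construct the inviscid solution that is regular at the repelling end, and resolve the damping only at the attractor. We use John's reduction to the boundary [J] and Kato's boundary cutoff [K]. The shear layer is a curved-wall version of Ogilvie's inner solution [O], which builds on [MS]. The gluing of annuli in §4 is modelled on the theory of complex rotation numbers [BG].

## 2. Energy estimates and approximation

For $t\ge0$, the number $(t-i\lambda)^{-1}$ has nonnegative real part, and
$$
(t-i\lambda)^{-1}=\frac i\lambda+\frac t{\lambda(\lambda+it)}=\frac i\lambda+\frac t{\lambda^2}+O(t^{3/2}).
$$
Also $\|T^{1/2}\partial_X\phi\|\le C|\phi|_\varepsilon$ for $\phi\in\mathcal V$. The spectral theorem therefore gives, for $\psi\in\mathcal V$,
$$
\operatorname{Re}\langle L_\varepsilon\psi,\psi\rangle\ge|\psi|_\varepsilon^2,\qquad|(L_\varepsilon-L_0)\psi|_*\le C|\psi|_\varepsilon .\tag{2.1}
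$$
By Lax–Milgram, (1.2) is uniquely solvable. Since $b=-(T-i\lambda)^{-1}\partial_X\psi_\varepsilon$,
$$
2D_\varepsilon=\operatorname{Re}\langle L_\varepsilon\psi_\varepsilon,\psi_\varepsilon\rangle=\operatorname{Re}\langle f,\psi_\varepsilon\rangle .\tag{2.2}
$$

Put $\mathcal D=-\mu\Delta+\nu\Delta^2-\lambda^{-2}\partial_X^2(\mu'-\kappa\Delta)$. The $O(t^{3/2})$ remainder above gives
$$
|(L_\varepsilon-L_0-\mathcal D)\psi|_*\le C\|T\partial_X\psi\|\le C\left(\mu\|\nabla\psi\|+\nu\|\nabla^3\psi\|\right).\tag{2.3}
$$
This holds for $\psi\in C_c^\infty(\Omega)$, and for all $\psi\in H^1_0$ if $\nu=0$.

The following seminorm measures the cost of replacing $w\in L^2(\Omega)$ by an element of $\mathcal V$:
$$
N(w)=\inf_{\phi\in\mathcal V}\Big(\|w-\phi\|+|\phi|_\varepsilon+|L_0(w-\phi)|_*\Big)\in[0,\infty].
$$
We call $w$ *negligible* if $N(w)\to0$.

Let $\delta=\nu^{1/2}$, so that $\delta\le h^{3/2}$, and let $d=\operatorname{dist}(\cdot,\partial\Omega)$. For $\nu>0$ choose a smooth $\theta_\delta$ that vanishes on $\{d<\delta\}$, equals $1$ on $\{d>3\delta\}$, and satisfies $|\nabla^k\theta_\delta|\le C_k\delta^{-k}$. For $\nu=0$ put $\theta_\delta=1$. Since $\Omega$ is Lipschitz, there is $C_0\ge3$ such that, with $\Omega_\delta=\{q\in\Omega:d(q)<C_0\delta\}$,
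$$
\|w\|_{L^2(d<3\delta)}\le C\delta\|\nabla w\|_{L^2(\Omega_\delta)}\qquad(w\in H^1_0).
$$
For $\nu>0$, $0\le k\le3$ and $w\in H^1_0\cap H^k$, Leibniz's rule then gives
$$
\delta^{k-1}\|\nabla^k((1-\theta_\delta)w)\|\le C\sum_{l=1}^{\max(k,1)}\delta^{l-1}\|\nabla^lw\|_{L^2(\Omega_\delta)} .\tag{2.4}
$$

**Lemma 4.** *(a) Every $w\in H^1_0$ is negligible, and $N(w)\le C\|\nabla w\|$.*

*(b) If $w\in H^2\cap H^1_0$ and $\tilde w=(1-\theta_\delta)w$, then*
$$
\|\tilde w\|+|\tilde w|_\varepsilon+|L_0\tilde w|_*\le C\left(\|\nabla w\|_{L^2(\Omega_\delta)}+\delta\|\nabla^2w\|_{L^2(\Omega_\delta)}\right).
$$
*In particular, $N(w)\le C(|w|_\varepsilon+\|\nabla w\|_{L^2(\Omega_\delta)})$.*

*Proof.* If $\nu=0$, take $\phi=w$. If $\nu>0$, two integrations by parts give $|L_0g|_*\le C\delta^{-1}\|g\|$ for $g\in L^2$. Together with (2.4), this proves (b).

For (a), let $\phi$ be the mollification of $\theta_\delta w$ at scale $\delta/2$. By (2.4) with $k=0,1$,
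$$
\delta^{-1}\|w-\phi\|+\|\nabla\phi\|+\delta\|\nabla^2\phi\|\le C\|\nabla w\| .
$$
This proves the bound. Functions in $C_c^\infty(\Omega)$ are negligible, so density finishes the proof. ∎

For a function $F$ on $\mathbb R$ or on $\partial\Omega$, put
$$
K_h(F)=\inf_{F=F^\flat+F^\sharp}\left(h^{-1/2}\|F^\flat\|_{L^2}+h^{1/2}\|F^\sharp\|_{H^1}\right).
$$
Any linear operation bounded on both $L^2$ and $H^1$ is bounded for $K_h$, uniformly in $h$. This applies to cutoffs, bi-Lipschitz changes of variable, and even reflection. If $F\in H^{1/2}$, splitting at frequency $1/h$ shows that $K_h(F)\to0$.

An *elementary wave with profile $F\in L^2(\mathbb R)$* is a function of one of the following two forms, possibly with $x$ and $y$ exchanged. In both, $\chi\in C^\infty(\overline\Omega)$ vanishes near the tangency points.

* **Type I:** $\chi F(x)$, where $\chi=0$ on $\partial\Omega$.
* **Type II:** $\chi\cdot\big(F(x)-F(\varphi(y))\big)$. Here $\chi$ is supported in a small rectangle in which $\partial\Omega$ is a graph $x=\varphi(y)$, with at most one corner and with $|\varphi'|$ bounded above and below.

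**Lemma 5.** *An elementary wave satisfies $N(w)\le CK_h(F)$, with $C$ independent of $F$.*

*Proof.* Write $K=K_h(F)$. Translate so that the corner in Type II, if there is one, lies at $x=0$.

*Step 1: smoothing the profile.* We construct a smooth function $F_h=F+I'$, with $I\in H^1(\mathbb R)$, such that $I(0)=0$, $F_h'(0)=0$, and
$$
h^{-3/2}\|I\|+h^{-1/2}\|I'\|+h^{1/2}\|F_h\|_{H^1}+h^{3/2}\|F_h\|_{H^2}\le CK .\tag{2.5}
$$
Let $F_1=\rho_h*F$ with an even mollifier $\rho$, and define $\widehat{I_1}=(\hat\rho(h\xi)-1)\hat F/(i\xi)$. Since $|\hat\rho(t)-1|\le C\min(1,t^2)$, the pair $F_1,I_1$ satisfies (2.5). The inequality $|g(0)|^2\le2\|g\|\|g'\|$ gives $|I_1(0)|\le ChK$ and $|F_1'(0)|\le Ch^{-1}K$. Choose $\zeta\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. Then
$$
I=I_1-\zeta(x/h)\left(I_1(0)+\tfrac12F_1'(0)x^2\right)
$$
has all the required properties.

*Step 2: the smoothed wave.* Let $w_h$ be $w$ with $F$ replaced by $F_h$. Since $F_h'(0)=0$, the function $F_h\circ\varphi$ is $C^1$ and piecewise smooth. Hence $w_h\in H^2\cap H_0^1$, and (2.5) gives $|w_h|_\varepsilon\le CK$.

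By transversality, each characteristic line meets $\Omega_\delta\cap\operatorname{supp}\chi$ in a set of length $O(\delta)$. Therefore
$$
\|\nabla w_h\|_{L^2(\Omega_\delta)}\le C(\delta/h)^{1/2}K .
$$
Lemma 4(b) gives $N(w_h)\le CK$. Also $\|w_h-w\|\le Ch^{1/2}K$.

*Step 3: the residual.* For $\phi\in C_c^\infty(\Omega)$,
$$
\int\chi I'(x)\,\partial_x\partial_y\bar\phi=-\int I'(x)\chi_y\,\partial_x\bar\phi=\int I(x)\,\partial_x(\chi_y\partial_x\bar\phi).
$$
This is bounded by $CK\min(h^{1/2}\|\nabla\phi\|,h^{3/2}\|\nabla^2\phi\|)$. That is at most $CK|\phi|_\varepsilon$, because either $\mu\ge h/2$ or $\nu\ge h^3/8$.

For Type II we must also treat $I'(\varphi(y))$. Put $\tilde I=(I\circ\varphi)/\varphi'$. This function is locally in $H^1$ because $I(0)=0$, and almost everywhere
$$
I'\circ\varphi=\tilde I'+\tilde I\varphi''/\varphi' .
$$
The first term is treated as above, with $x$ and $y$ exchanged. The second is a function of $y$ with $L^2$ norm $O(h^{3/2}K)$, and one integration by parts suffices. Thus $|L_0(w_h-w)|_*\le CK$, which completes the proof. ∎

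## 3. The control estimate

Extend $f\in L^2(\Omega)$ by zero, and put
$$
\Psi(x,y)=(ic)^{-1}\int_{-\infty}^x\int_{-\infty}^yf .
$$
Then $L_0\Psi=f$ and $\Psi$ is continuous. Moreover $|\partial_x\Psi|\le k_1(x)$ and $|\partial_y\Psi|\le k_2(y)$, with $\|k_i\|_{L^2}\le C\|f\|$. Since $x$ and $y$ are at most two-to-one on $\partial\Omega$, the chain rule and density give
$$
\|\Psi\|_{H^1(\Omega)}+\|\Psi\|_{H^1(\partial\Omega)}\le C\|f\| .
$$

Call $v_1\in L^2(\partial\Omega)$ *admissible* if, with $v_2=v_1+\Psi|_{\partial\Omega}$, we have $v_i\circ\gamma_i=v_i$ for $i=1,2$. In that case $v_1=F(x)$ and $v_2=G(y)$ on $\partial\Omega$ for some functions $F,G$. The function
$$
w=\Psi+F(x)-G(y)\in L^2(\Omega)\tag{3.1}
$$
solves $L_0w=f$, and the right side of (3.1) vanishes almost everywhere on $\partial\Omega$.

**Lemma 6.** *Let $v_1$ be admissible and of class $H^1$ on a fixed neighbourhood $\mathcal T\subset\partial\Omega$ of the tangency points. Then*
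$$
N(w)\le C\left(\|f\|+K_h(v_1)+\|v_1\|_{H^1(\mathcal T)}\right).
$$
*If $v_1\in H^{1/2}$ near a point $q\in\partial\Omega$, then $\chi w$ is negligible for smooth $\chi$ supported sufficiently near $q$.*

*Proof.* Use a partition of unity, and let $\chi$ be supported near $q\in\overline\Omega$.

If $q$ is interior, $\chi w$ is the sum of $\chi\Psi\in H^1_0$ and two waves of Type I.

Suppose $q$ is a boundary point but not a tangency point. After exchanging $x$ and $y$ if necessary, the boundary near $q$ is $x=\varphi(y)$, and
$$
\chi w=\chi\cdot\big(F(x)-F(\varphi(y))\big)+\chi\cdot\big(\Psi(x,y)-\Psi(\varphi(y),y)\big).
$$
This is a wave of Type II plus a function in $H^1_0$.

In both cases the profiles are obtained from $v_1$ or $v_2$ by a cutoff and a bi-Lipschitz change of variable. At a corner where $x$ is extremal we also use an even reflection. Note that $K_h(v_2)\le K_h(v_1)+C\|f\|$.

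Finally, let $q$ be a tangency point, say for $x$. Then $y$ is a smooth boundary coordinate, so $G\in H^1$ locally. Write the boundary as $x=\varphi(y)$. The chord of $\Omega$ at level $x=\varphi(y)$ has length comparable to $|\varphi'(y)|$. Hence, locally,
$$
\iint_\Omega|F'(x)|^2\,dx\,dy\le C\int|F'(\varphi(y))|^2|\varphi'(y)|^2\,dy\le C\|v_1\|^2_{H^1(\mathcal T)} .
$$
Thus $\chi w\in H^1$. It is continuous and vanishes on $\partial\Omega$, so it lies in $H^1_0$.

Lemmas 4(a) and 5 now give both assertions. ∎

**Lemma 7.** *For every $f\in L^2(\Omega)$ there is an admissible $v_1\in H^1_{\rm loc}(\partial\Omega\setminus\Sigma)$ for which $\|w\|+N(w)\le C\|f\|$.*

*Proof.* Put $e=\Psi\circ\gamma_2-\Psi$ on $\partial\Omega$. Admissibility means
$$
v_1\circ\gamma_1=v_1,\qquad v_1-v_1\circ\beta=e .
$$
Using a fixed smooth cutoff, write $e=e_++e_-$, where $e_\pm$ vanishes near $\Sigma^\pm$. Define
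$$
v=\sum_{k\ge0}e_+\circ\beta^k-\sum_{k\ge1}e_-\circ\beta^{-k},\qquad v_1=\tfrac12(v+v\circ\gamma_1).\tag{3.2}
$$
The sums are locally finite off $\Sigma$, and $v-v\circ\beta=e$. Composing this identity with $\gamma_2$, and using $e\circ\gamma_2=-e$, shows that $v\circ\gamma_1$ solves the same equation. So $v_1$ satisfies both identities. Its $H^1$ norm on each compact arc of $\partial\Omega\setminus\Sigma$ is $O(\|f\|)$.

Near $p\in\Sigma$, take a linearizing coordinate $z$ for whichever of $\beta^{\pm n}$ contracts, with multiplier $m$. Scale it so that it covers $|z|\le1$. Then
$$
v_1(mz)-v_1(z)=e_p(z),\qquad\|e_p\|_{H^1}\le C\|f\|,\tag{3.3}
$$
where $e_p$ is a finite sum of terms $\pm e\circ\beta^k$. Since $|e_p(z)-e_p(0)|\le C|z|^{1/2}\|f\|$, iteration gives
$$
v_1(z)=a_p\log|z|+O(\|f\|),\qquad a_p=e_p(0)/\log m .
$$
Let $n_k$ be the $L^2$ norm of $v_1'$ on $\{m^{k+1}<|z|<m^k\}$. Differentiating (3.3) gives $m^{1/2}n_{k+1}\le n_k+C\|f\|$. Hence $n_k\le Cm^{-k/2}\|f\|$, and
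$$
\int_{h<|z|<1}|v_1'|^2\,dz\le Ch^{-1}\|f\|^2 .
$$

Replace $v_1$ on each interval $|z|<h$ by its affine interpolant. The resulting function has $H^1$ norm $O(h^{-1/2}\|f\|)$. It differs from $v_1$ by $O(h^{1/2}\|f\|)$ in $L^2$. Thus $\|v_1\|_{L^2}+K_h(v_1)\le C\|f\|$, and Lemma 6 applies. ∎

**Proof of Theorem 1.** Apply Lemma 7 with $\psi$ in place of $f$. We obtain $\phi\in\mathcal V$ with
$$
\|\phi\|+|\phi|_\varepsilon+|\psi-L_0\phi|_*\le C\|\psi\| .
$$
Suppose $L_0\psi=f+r$. Since $L_0$ is skew-symmetric on $\mathcal V$,
$$
\|\psi\|^2=\langle\psi,\psi-L_0\phi\rangle-\langle f+r,\phi\rangle\le C\left(|\psi|_\varepsilon+\|f\|+|r|_*\right)\|\psi\| .
$$
This is (1.3).

If $L_\varepsilon\psi=f+r$, the second inequality in (2.1) shows that the same bound on $\|\psi\|$ holds. The first inequality gives $|\psi|_\varepsilon^2\le\|f\|\|\psi\|+|r|_*|\psi|_\varepsilon$. Together these imply (1.4). ∎

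## 4. The outgoing inviscid solution

From now on assume (H3). In this section $f$ is smooth. We define $\Psi$ using a $C_c^\infty(\mathbb R^2)$ extension of $f$ whose $L^2$ norm is at most $2\|f\|$. Then $\Psi$ is smooth and §3 applies unchanged.

**Proposition 8.** *There are an admissible $v_1\in H^{1/2}_{\rm loc}(\partial\Omega\setminus\Sigma)$ and functions $W_\Lambda\in\mathcal W_\Lambda$ with the following properties.*

1. *The function $v_1$ is smooth near each point of $\partial\Omega\setminus\Sigma$ whose orbit contains no corner. In particular, it is smooth near the tangency points.*
2. *Near the base vertex of $\Lambda$, the function $v_1(z)-W_\Lambda(z+i0)$ is smooth.*
3. $\displaystyle\|W_\Lambda\|^2_\Lambda\ge\frac\pi{4(1-\lambda^2)\log(1/m_\Lambda)}\Big|\oint_\Lambda\mathbf f\cdot d\mathbf r\Big|^2$.

We denote the corresponding solution (3.1) by $\psi_0$.

*Proof. Step 1: reduction to annuli.* Let $v_1^0$ be the function given by (3.2). It has property 1. At a base vertex $p$, the function $e_p$ in (3.3) is smooth near $0$. So is
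$$
S(z)=-\sum_{k\ge0}\big(e_p(m^kz)-e_p(0)\big),
$$
and $S(mz)-S(z)=e_p(z)-e_p(0)$. Therefore
$$
v^0_1=a_p\log(z+i0)+S(z)+\varpi(z),\qquad\varpi(mz)=\varpi(z).
$$

Let $\mathcal A$ be the disjoint union of the annuli $\mathcal A_\Lambda=\mathbb H/(z\sim m_\Lambda z)$, and let $\mathcal C=\partial\mathcal A$. Every nonperiodic $\beta$-orbit converges in forward time to the orbit of exactly one base vertex. This identifies $\mathcal C$ with $(\partial\Omega\setminus\Sigma)/\beta$, preserving orientation. The quotient map is locally bi-Lipschitz, and it is smooth away from the orbits of corners.

The map $\gamma_1$ induces an orientation-reversing bi-Lipschitz involution $\Theta$ of $\mathcal C$. We regard $\varpi$ as an element of $H^1(\mathcal C)$. Both $\Theta$ and $\varpi$ are smooth off the finite set $\mathcal C_0$ coming from the orbits of corners.

We will find a holomorphic $H\in H^1(\mathcal A)$ whose trace satisfies
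$$
H-H\circ\Theta=\varpi-\varpi\circ\Theta .\tag{4.1}
$$

*Step 2: solving (4.1) up to a locally constant function.* On $H^{1/2}(\mathcal C)$ consider the bounded Hermitian form
$$
[g,k]=\frac1{2i}\int_{\mathcal C}\bar k\,dg=\int_{\mathcal A}\left(g_z\overline{k_z}-g_{\bar z}\overline{k_{\bar z}}\right)d\mathrm{Area}.
$$
The second expression is valid for any $H^1$ extensions, by Stokes' theorem. Composition with $\Theta$ is bounded on $H^{1/2}$ by interpolation. Since $\Theta$ reverses orientation,
$$
[g\circ\Theta,k\circ\Theta]=-[g,k].\tag{4.2}
$$

Let $\mathcal P$ be the space of holomorphic functions in $H^1(\mathcal A)$, modulo locally constant functions. It is a Hilbert space for $[\cdot,\cdot]$. By (4.2), $[H\circ\Theta,H]$ is purely imaginary. Hence the form $[H-H\circ\Theta,k]$ is coercive on $\mathcal P$. Lax–Milgram gives $H$ such that
$$
\varrho=H-H\circ\Theta-(\varpi-\varpi\circ\Theta)
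$$
satisfies $[\varrho,k]=0$ for all $k\in\mathcal P$.

On each annulus, the harmonic extension of $\varrho$ is the sum of a holomorphic function, an antiholomorphic function and a multiple of $\arg z$. The last is locally constant on $\mathcal C$. The holomorphic part is constant because $\varrho$ is orthogonal to $\mathcal P$. Since $\varrho\circ\Theta=-\varrho$, (4.2) gives $[\varrho,\varrho]=0$, so the antiholomorphic part is constant too. Thus $\varrho$ is locally constant on $\mathcal C$.

*Step 3: removing the constants.* Lift $\varrho$ to $\partial\Omega\setminus\Sigma$. It takes a value $\varrho(I)$ on each component arc $I$, and $\varrho(\gamma_iI)=-\varrho(I)$. Let $I^\pm\in\Sigma^\pm$ be the endpoints of $I$. Put $\operatorname{sgn}I=1$ if $I$ runs positively from $I^-$ to $I^+$, and $\operatorname{sgn}I=-1$ otherwise.

Each $\gamma_i$ preserves this sign, so $\sum_I\operatorname{sgn}(I)\varrho(I)=0$. Going once around $\partial\Omega$, we can therefore define $\alpha:\Sigma\to\mathbb C$ with
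$$
\alpha(I^+)-\alpha(I^-)=\varrho(I)\quad\text{for every }I .
$$
The function $\alpha\circ\gamma_i$ solves the same equations. Hence $\alpha\circ\gamma_i-\alpha$ is constant, and the constant is zero because $\gamma_i$ is an involution. So $\alpha$ takes a single value on each attractor $\Lambda$. Subtracting that value from $H$ on $\mathcal A_\Lambda$ gives (4.1).

*Step 4: properties 1 and 2.* By (4.1), $H-\varpi$ lifts to a function on $\partial\Omega\setminus\Sigma$ that is invariant under both $\gamma_i$. The lift is locally in $H^{1/2}$. It lies in $L^2(\partial\Omega)$, being dilation-periodic near each point of $\Sigma$. Add it to $v_1^0$ to define $v_1$. Property 2 then holds with
$$
W_\Lambda=a_p\log z+H|_{\mathcal A_\Lambda}.
$$

The boundary value of a holomorphic function of polynomial growth on $\mathbb H$ has wave front set in $\{\xi>0\}$ [Hö, Theorem 8.1.6]. This applies to $H$. Off $\mathcal C_0$, the wave front set of $H\circ\Theta$ lies in $\{\xi<0\}$, while $H-H\circ\Theta$ is smooth. Hence $H$ is smooth off $\mathcal C_0$, which proves property 1.

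*Step 5: property 3.* The functions $1/z$ and $H'$ are orthogonal on a fundamental half-annulus, because $H$ is periodic along rays. Thus
$$
\|W_\Lambda\|_\Lambda^2\ge\pi|a_p|^2\log(1/m)=\frac{\pi|e_p(0)|^2}{\log(1/m)} .
$$
Furthermore,
$$
e_p(0)=\sum_{k=0}^{n-1}\big(\Psi(p_{2k})-\Psi(p_{2k+1})\big)=-\oint_\Lambda\partial_x\Psi\,dx .
$$
The form $\partial_x\Psi\,dx-\frac J{ic}\,\mathbf f\cdot d\mathbf r$ is closed, and $\Omega$ is simply connected. Hence $|e_p(0)|=(J/c)\,|\oint_\Lambda\mathbf f\cdot d\mathbf r|$. Since $J/c=1/(2\sqrt{1-\lambda^2})$, property 3 follows. ∎

## 5. The shear layer

### 5.1. Fourier representation

Let $A\in L^2_{\rm loc}(0,\infty)$ satisfy $A(m\xi)=A(\xi)$, and put
$$
W(z)=\int_0^\infty\big(e^{iz\xi}-\mathbf 1_{\xi<1}\big)A(\xi)\frac{d\xi}\xi,\qquad z\in\mathbb H .\tag{5.1}
$$
For $A=\xi^{-it}$ with $t\in2\pi\mathbb Z/\log m$, we get $W'=i\Gamma(1-it)(-iz)^{it-1}$. By Laurent expansion on the annulus, these modes form an orthogonal basis of $\mathcal W_\Lambda$. We have
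$$
|\Gamma(1-it)|^2=\frac{\pi t}{\sinh\pi t},\qquad\int_{-\pi/2}^{\pi/2}e^{-2t\theta}d\theta=\frac{\sinh\pi t}t .
$$
Consequently $A\mapsto W$ is a bijection onto $\mathcal W_\Lambda$, and
$$
\|W\|_\Lambda^2=\pi\int_m^1|A|^2\frac{d\xi}\xi .\tag{5.2}
$$

We always use the representative (5.1), and we write $W$ also for its boundary value. This boundary value lies in $H^{1/2}_{\rm loc}(\mathbb R\setminus0)$ by the trace theorem. Splitting (5.1) at $\xi=1$ and $\xi=1/h$ and using Plancherel's theorem gives
$$
K_h(\chi W)\le C_\chi\|W\|_\Lambda\qquad(\chi\in C_c^\infty(\mathbb R)).\tag{5.3}
$$

Call $W$ *regular* if $A$ is smooth. Regular elements are dense in $\mathcal W_\Lambda$. If $\partial\Omega$ is smooth, the functions $W_\Lambda$ of Proposition 8 are regular. Indeed, $H$ is then smooth on the closed annuli, so the Fourier coefficients of $A$ decay rapidly.

### 5.2. Coordinates along an attractor

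Let $\Lambda_j=[p_j,p_{j+1}]$, extended periodically to all $j\in\mathbb Z$. For even $j$, this segment is traversed in the direction $\iota\,\partial_x$ for some sign $\iota$. Put
$$
\sigma_j=\iota\,(x-x(p_j)),\qquad\eta_j=-\iota\,(y-y(p_j)).
$$
For odd $j$, exchange the roles of $x$ and $y$. In both cases
$$
L_0=-ic\,\partial_{\eta_j}\partial_{\sigma_j},\qquad\Lambda_j=\{\eta_j=0,\ 0\le\sigma_j\le\ell_j\}
$$
for some $\ell_j>0$.

If $(x',y')$ is the positive tangent at a vertex, the inward characteristic directions there are $-\operatorname{sgn}(y')\partial_x$ and $\operatorname{sgn}(x')\partial_y$. It follows that $\eta_{j-1}$ and $\eta_j$ both increase along $\partial\Omega$ at $p_j$ when $j$ is even, and both decrease when $j$ is odd.

Define germs $z_j=z_j(\eta_j)$ by requiring $z_0=z$ on $\partial\Omega$ near $p_0$, and $z_{j-1}=z_j$ on $\partial\Omega$ near $p_j$. Then
$$
t_j:=z_j'(0)>0,\qquad z_{j+2n}=z_j/m,\qquad t_{j+2n}=t_j/m .
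$$

Take thin strips $R_j=\overline\Omega\cap\{|\eta_j|<r_0\}$. Choose $r_0$ so small that the strips avoid all corners and tangency points, distinct parallel strips are disjoint, and the end arcs around distinct vertices are disjoint.

On $R_j$, let $s_j$ be the function that is affine on each chord $\eta_j=\text{const}$ and runs from $0$ to $\ell_j$ in the direction of increasing $\sigma_j$. Then $(z_j,s_j)$ are smooth coordinates, and $s_j=\sigma_j$ on $\Lambda_j$. Put
$$
\tau_j=\frac{j+s_j/\ell_j}{2n},\qquad\chi_j=\chi(m^{\tau_j}z_j),
$$
where $\chi\in C_c^\infty(\mathbb R)$ equals $1$ near $0$ and has sufficiently small support. Then $\chi_{j+2n}=\chi_j$, and $\chi_{j-1}=\chi_j$ on $\partial\Omega$ near $p_j$.

### 5.3. Definition of the layer

Let $\bar\mu=\mu+\mu'$ and $\bar\nu=\nu+\kappa$. Define the accumulated damping
$$
\Phi_j(s,\xi)=\frac{\bar\mu\,\xi}c\Big(t_js+\sum_{i<j}t_i\ell_i\Big)+\frac{\bar\nu\,\xi^3}c\Big(t_j^3s+\sum_{i<j}t_i^3\ell_i\Big).
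$$
The sums run over all integers $i<j$ and converge geometrically. We have
$$
\Phi_{j+1}(0,\xi)=\Phi_j(\ell_j,\xi),\qquad\Phi_{j+2n}(s,\xi)=\Phi_j(s,\xi/m).
$$
Put
$$
U_j(z,s)=\int_0^\infty\big(e^{iz\xi-\Phi_j(s,\xi)}-\mathbf 1_{\xi<1}\big)A(\xi)\frac{d\xi}\xi,\qquad
V_j=U_j(z_j,s_j)+\tau_j\int_1^{1/m}A\frac{d\xi}\xi .
$$
The substitution $\xi\mapsto m\xi$ shows that $V_{j+2n}=V_j$. Also $V_{j-1}=V_j$ on $\partial\Omega$ near $p_j$.

For a family $W=(W_\Lambda)$, put $\|W\|^2=\sum_\Lambda\|W_\Lambda\|^2_\Lambda$ and
$$
B_\varepsilon[W]=\sum_\Lambda\sum_{j=0}^{2n-1}(-1)^{j+1}\chi_jV_j .\tag{5.4}
$$
This function is smooth on $\overline\Omega$ and vanishes on $\partial\Omega$. Define $B_0[W]$ by the same formula, with $W_\Lambda(z_j)$ in place of $U_j$.

**Lemma 9.** *For all $W$ and $k=1,2,3$,*
$$
N(B_0)\le C\|W\|,\qquad\|B_\varepsilon-B_0\|\le Ch^{1/2}\|W\|,
$$
$$
\|\nabla^kB_\varepsilon\|\le Ch^{1/2-k}\|W\|,\qquad\|\nabla^kB_\varepsilon\|_{L^2(\Omega_\delta)}\le C\delta^{1/2}h^{1/2-k}\|W\| .
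$$
*In particular, $|B_\varepsilon|_\varepsilon\le C\|W\|$.*

*Proof.* Localized in the interior, $B_0$ is a sum of smooth terms and waves of Type I. Near the boundary arc around $p_j$ it equals, up to sign and a smooth function vanishing on $\partial\Omega$,
$$
\chi_{j-1}\big(W_\Lambda(z_{j-1})-W_\Lambda(z_j)\big)+(\chi_{j-1}-\chi_j)W_\Lambda(z_j).\tag{5.5}
$$
After localization, these two terms are waves of Types II and I. Lemmas 4 and 5, together with (5.3), give the bound on $N(B_0)$.

Let $\vartheta=\mu\xi+\nu\xi^3$. For $0\le j<2n$ and $0\le s\le\ell_j$,
$$
\Phi_j\asymp\partial_s\Phi_j\asymp\vartheta,\qquad h\xi-1\le\vartheta\le h\xi+(h\xi)^3 .
$$
Apply Plancherel's theorem in $z$ and sum over the periods of $A$. For $l\ge0$ and $k\ge1$ we obtain, uniformly in $s$,
$$
\|\partial_s^l(U_j-W_\Lambda)\|_{L^2_z}\le Ch^{1/2}\|W\|,\qquad\|\partial_z^k\partial_s^lU_j\|_{L^2_z}\le Ch^{1/2-k}\|W\| .\tag{5.6}
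$$
In particular, $\partial_s^lV_j$ is $O(\|W\|)$ in $L^2_z$ on $\operatorname{supp}\chi_j$. The set $\Omega_\delta\cap\operatorname{supp}\chi_j$ lies in $\{\min(s,\ell_j-s)\le C\delta\}$. Integrating in $s$ gives the remaining bounds. ∎

**Lemma 10.** *Let $W$ be regular, and put $\tilde B=\theta_\delta B_\varepsilon[W]\in\mathcal V$. Then*
$$
\|\tilde B-B_0\|+|\tilde B-B_\varepsilon|_\varepsilon+|L_\varepsilon\tilde B-L_0B_0|_*\le C_Wh^{1/4},\tag{5.7}
$$
$$
\operatorname{Re}\langle L_\varepsilon\tilde B,\tilde B\rangle\to2\sqrt{1-\lambda^2}\,\|W\|^2 .\tag{5.8}
$$

*Proof.* Constants in this proof may depend on $W$.

*Step 1: the wall.* Lemmas 4(b) and 9 give
$$
\|\tilde B-B_\varepsilon\|+|\tilde B-B_\varepsilon|_\varepsilon+|L_0(\tilde B-B_\varepsilon)|_*\le C(\delta/h)^{1/2}\le Ch^{1/4}.
$$
Integration by parts gives $|\mathcal D(\tilde B-B_\varepsilon)|_*\le C|\tilde B-B_\varepsilon|_\varepsilon$. By (2.3), (2.4) and Lemma 9,
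$$
|(L_\varepsilon-L_0-\mathcal D)\tilde B|_*\le C\big(h^{1/2}+(\delta/h)^{1/2}\big)\le Ch^{1/4}.\tag{5.9}
$$
To prove (5.7) it now suffices to show that, on each strip,
$$
|L_0(\chi_jE)+\mathcal D(\chi_jV_j)|_*\le Ch^{1/2},\qquad E=U_j-W_\Lambda .\tag{5.10}
$$

*Step 2: cancellation of the main terms.* We drop the index $j$ from $U,V,z,s,t,\Phi$. In the coordinates $(z,s)$,
$$
\partial_\sigma=a_1\partial_s,\qquad\partial_\eta=a_2\partial_z+a_3\partial_s,
$$
with smooth coefficients satisfying $a_1=1$ and $a_2=t$ at $z=0$. Recall that $|\nabla\eta|=1$ and $|\partial_X\eta|=\lambda$. The main part of the expression in (5.10) is therefore
$$
\chi_j\left(-ict\,\partial_z\partial_s-\bar\mu t^2\partial_z^2+\bar\nu t^4\partial_z^4\right)U .
$$
It vanishes, because $c\,\partial_s\Phi=\bar\mu t\xi+\bar\nu t^3\xi^3$.

The derivatives of $\chi_j$ vanish near $z=0$. Hence every remaining term has the form $aR$, where $a$ is supported in $\operatorname{supp}\chi_j$ and is bounded in $C^\infty$ uniformly in $\varepsilon$. The factor $R$ is one of the following, with $0\le l\le4$:

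1. $\partial_s^lE$ or $z\partial_z\partial_s^lE$;
2. $\mu z\partial_z^2U$, $\ \mu\partial_z\partial_s^lU$, $\ \nu z\partial_z^4U$, or $\nu\partial_z^k\partial_s^lU$ with $1\le k\le3$;
3. $(\mu+\nu)\partial_s^lV$.

*Step 3: the remaining terms.* Terms of the third kind have $|aR|_*\le C(\mu+\nu)^{1/2}\le Ch^{1/2}$, by Poincaré's inequality.

For the others, take the Fourier transform in $z$. It is supported in $\xi\ge0$. Multiplication by $z$ becomes $i\partial_\xi$, and it produces no delta mass because the function being differentiated vanishes at $\xi=0$.

Put $Q(\xi)=\mu+\nu\langle\xi\rangle^2$. We have $|A|+|\xi A'|\le C$ and $\xi\partial_\xi\Phi\le3\Phi$. Therefore $|\hat R|\le C\min(\vartheta,1)/\xi$ for terms of the first kind, and $|\hat R|\le CQe^{-\Phi/2}$ for terms of the second kind. In both cases
$$
|\hat R(\xi,s)|\le C\min\big(Q(\xi),\langle\xi\rangle^{-1}\big).
$$

For $\phi\in C_c^\infty(\Omega)$, with the Jacobian absorbed into $a$, we have
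$$
\iint\langle\xi\rangle^2Q\,|\widehat{\bar a\phi}|^2\,d\xi\,ds\le C|\phi|_\varepsilon^2 .
$$
By Cauchy–Schwarz, and splitting the integral at $\xi=1/h$,
$$
|aR|_*^2\le C\int_0^\infty\langle\xi\rangle^{-2}\min\big(Q,\langle\xi\rangle^{-1}\big)\,d\xi\le C(\mu+\nu/h+h^2)\le Ch .
$$
This proves (5.10), and hence (5.7).

*Step 4: the dissipation.* By Step 1 and the skew-symmetry of $L_0$,
$$
\operatorname{Re}\langle L_\varepsilon\tilde B,\tilde B\rangle=|B_\varepsilon|_\varepsilon^2+\lambda^{-2}\big(\mu'\|\partial_XB_\varepsilon\|^2+\kappa\|\nabla\partial_XB_\varepsilon\|^2\big)+o(1).
$$
By (5.6), only the terms in which every derivative falls on the $z$ variable of some $U_j$ contribute to the limit.

We have $|(\xi\partial_\xi)^l(e^{-\Phi_j}A)|\le C_le^{-h\xi/C}$. Dyadic decomposition in $\xi$ and integration by parts therefore give
$$
|\partial_z^kU_j|\le C(|z|+h)^{-k},\qquad k=1,2 .
$$
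Distinct strips are disjoint or transversal, so this bound makes their cross terms $O(h\log^2h)$. It also lets us replace $\chi_j$ by $1$ and freeze all coefficients at $z=0$, with error $O(h|\log h|)$.

Up to $o(1)$, the contribution of $\Lambda$ is thus
$$
\begin{aligned}
&\sum_{j=0}^{2n-1}\frac1{Jt_j}\int_0^{\ell_j}\!\!\int_{\mathbb R}\big(\bar\mu t_j^2|\partial_zU_j|^2+\bar\nu t_j^4|\partial_z^2U_j|^2\big)\,dz\,ds\\
&\qquad=\frac{2\pi c}J\sum_{j=0}^{2n-1}\int_0^{\ell_j}\!\!\int_0^\infty(\partial_s\Phi_j)e^{-2\Phi_j}|A|^2\frac{d\xi}\xi\,ds\\
&\qquad=\frac{\pi c}J\int_0^\infty\big(e^{-2\Phi_0(0,\xi)}-e^{-2\Phi_0(0,\xi/m)}\big)|A|^2\frac{d\xi}\xi .
\end{aligned}
$$
By the periodicity of $A$, the last integral equals
$$
\lim_{r\downarrow0}\int_r^{r/m}e^{-2\Phi_0(0,\xi)}|A|^2\frac{d\xi}\xi=\int_m^1|A|^2\frac{d\xi}\xi .
$$
The damping parameters have dropped out. Since $c/J=2\sqrt{1-\lambda^2}$, (5.2) gives (5.8). ∎

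## 6. Proofs of Theorems 2 and 3

Let $\mathbf f$ be smooth, and let $\psi_0$ and $W$ be given by Proposition 8.

**Lemma 11.** *The function $w=\psi_0-B_0[W]$ is negligible. If $\partial\Omega$ is smooth, then $N(w)\le C_{\mathbf f}h^{1/2}$.*

*Proof.* Near each vertex, $F(x)-G(y)$ is smooth along $\partial\Omega$. Starting from property 2 of Proposition 8 and following the attractor, we find the following near $\eta_j=0$: the function $G(y)-W_\Lambda(z_j)$ is smooth for even $j$, and $F(x)-W_\Lambda(z_j)$ is smooth for odd $j$.

Now localize $w$ near a point $q\in\overline\Omega$. There are three cases.

* **$q\in\Sigma$.** Both relevant cutoffs $\chi_j$ equal $1$ near $q$. So $w$ is smooth there and vanishes on $\partial\Omega$. Lemma 4(a) applies.
* **$q\in\partial\Omega\setminus\Sigma$.** The localization of $\psi_0$ is negligible by Lemma 6. The localization of $B_0$ is negligible by (5.5) and Lemmas 4 and 5, because $z_j(q)\ne0$ and $W_\Lambda\in H^{1/2}_{\rm loc}(\mathbb R\setminus0)$.
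* **$q\in\Omega$.** Up to a smooth function,
$$
w=\Big(F(x)-\sum_{\Lambda,\ j\text{ odd}}\chi_jW_\Lambda(z_j)\Big)-\Big(G(y)-\sum_{\Lambda,\ j\text{ even}}\chi_jW_\Lambda(z_j)\Big).
$$
If $q$ lies on a segment $\Lambda_j$ with $j$ odd, the first bracket is smooth near $q$. Otherwise its localization is a sum of Type I waves with $H^{1/2}$ profiles. The second bracket is treated in the same way.

A partition of unity shows that $w$ is negligible.

If $\partial\Omega$ is smooth, all the profiles above are smooth. At a tangency point, say for $x$, the function $v_1$ is smooth and even in a Morse coordinate. By Whitney's theorem [Wh], it is a smooth function of the square of that coordinate, so $F$ is smooth up to the endpoint. Thus $w\in C^\infty(\overline\Omega)\cap H^1_0$. Lemma 4(b) gives
$$
N(w)\le C_{\mathbf f}(\mu^{1/2}+\delta^{1/2})\le C_{\mathbf f}h^{1/2}.\qquad\blacksquare
$$

**Proof of Theorem 3.** Let $W^\#$ be regular. Put $\tilde B=\theta_\delta B_\varepsilon[W^\#]$ and $w^\#=\psi_0-B_0[W^\#]$. Since $L_0\psi_0=f$, every $\phi\in\mathcal V$ satisfies
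$$
L_\varepsilon(\tilde B+\phi-\psi_\varepsilon)=\big(L_\varepsilon\tilde B-L_0B_0[W^\#]\big)+(L_\varepsilon-L_0)\phi+L_0(\phi-w^\#).
$$
Apply (1.4) with this right side as $r$. Use (2.1) and (5.7), and take the infimum over $\phi$. The result is
$$
\|\psi_\varepsilon-\psi_0\|+|\psi_\varepsilon-\tilde B|_\varepsilon\le C_{W^\#}h^{1/4}+CN(w^\#),\tag{6.1}
$$
where $C$ does not depend on $W^\#$.

We have $w^\#=w+B_0[W-W^\#]$. Lemmas 9 and 11 therefore give
$$
\limsup_{h\to0}N(w^\#)\le C\|W-W^\#\|,\qquad|B_\varepsilon[W-W^\#]|_\varepsilon\le C\|W-W^\#\| .
$$
Let $h\to0$ and then $W^\#\to W$. This proves that $\psi_\varepsilon\to\psi_0$ in $L^2$ and that $|\psi_\varepsilon-B_\varepsilon[W]|_\varepsilon\to0$.

By (2.1), the map $\phi\mapsto(\operatorname{Re}\langle L_\varepsilon\phi,\phi\rangle)^{1/2}$ is a norm on $\mathcal V$ bounded by $C|\phi|_\varepsilon$. Hence (2.2), (5.8) and (6.1) give
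$$
\limsup_{h\to0}\Big|D_\varepsilon^{1/2}-(1-\lambda^2)^{1/4}\|W^\#\|\Big|\le C\|W-W^\#\| .
$$
Letting $W^\#\to W$ proves (1.6).

If $\partial\Omega$ is smooth, we may take $W^\#=W$. Then (1.7) follows from (6.1), (5.7), Lemma 11 and (2.2). ∎

**Proof of Theorem 2.** By (1.4), the maps $\mathbf f\mapsto\psi_\varepsilon$ are uniformly bounded from $H^1$ to $L^2$. By Theorem 3 they converge on the dense subspace $C^\infty(\overline\Omega)$. Hence they converge for every $\mathbf f\in H^1$.

By (2.2), $D_\varepsilon\to D_0=\frac12\operatorname{Re}\langle f,\psi_0\rangle$. This is a continuous nonnegative quadratic form in $\mathbf f$.

For smooth $\mathbf f$, inequality (1.5) follows from (1.6) and property 3 of Proposition 8. It extends to $H^1$ because circulation is continuous on $H^1$, by the trace theorem. The zero set of $D_0$ is a closed subspace. It is proper because circulation around an attractor is a nonzero functional. ∎
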